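\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Wdot}{\dot W^{-1,1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Vortex motion without well-prepared data]{Gross--Pitaevskii vortices of logarithmic energy\\ can follow arbitrary paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

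\begin{document}

\begin{abstract}
We study vortices of the Gross--Pitaevskii equation with a critically-scaled inhomogeneity, for data that have energy $O(|\log\e|)$ but are not well prepared. We show that there is then no motion law. In a strictly convex domain other than a disc, with a background whose rays do not focus, every Lipschitz motion of point vortices in which equal signs do not meet is a limit of exact solutions. On the homogeneous torus, conservation of momentum is the only further constraint. An excess energy of $2\pi|\log\e|$ suffices to violate the point vortex law. On the torus this constant is shown to be sharp when a weak damping is added.
\end{abstract}

\maketitle

\section{Introduction}

We study the limit $\e\to0$ for solutions of
\begin{equation}\label{e:gp}
i\p_tu=\Delta u+\frac1{\e^2}(p_\e^2-|u|^2)u,\qquad p_\e^2=1+\frac{Q(x)}{\lambda},\qquad \lambda=|\log\e|.
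\end{equation}
The equation is posed on a smooth, bounded, simply connected domain $\Omega\subset\R^2$ with Neumann conditions, or on $\T^2=\R^2/\Z^2$. We identify $\R^2$ with $\C$, write $x\cdot y$ or $(x,y)$ for the real scalar product, and set $\nabla^\perp=i\nabla$.

Kurzke, Marzuola and Spirn \cite{KMS} proved that the vortices of \eqref{e:gp} solve a Hamiltonian ODE in which they feel both $Q$ and one another. As in the earlier derivations of such laws, the data must be well prepared: their energy exceeds the least value compatible with their vortices by $o(1)$. Vortices make sense in the limit under the much weaker condition that the energy is $O(\lambda)$. For the Ginzburg--Landau heat flow this weaker condition already yields a motion law \cite{BOS1,BOS2}, and it is natural to ask whether the same is true for \eqref{e:gp}.

We show that it is not, and that the vortices can be made to do almost anything. The cause is a dipole of size $\delta\to0$. Such a dipole is invisible in the limit, but it carries momentum of order $\delta$ at a speed of order $1/\delta$. If it bounces between two vortices, it pushes them apart with a force of order one.

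\subsection{Background potential}

As in \cite{KMS} we write $u=\eta_\e w$, where $\eta_\e$ is the positive ground state, and put $a=\eta_\e^2=1+Q_\e/\lambda$. We also allow a damping coefficient $\kappa\ge0$, so that
\begin{equation}\label{e:w}
(\kappa+i)\p_tw=\Delta w+\frac{\nabla a}{a}\cdot\nabla w+\frac{a}{\e^2}(1-|w|^2)w .
\end{equation}
Equation \eqref{e:gp} is the case $\kappa=0$. The energy is
\[
E_\e(w)=\int\frac a2|\nabla w|^2+a^2\Pi,\qquad \Pi=\frac{(1-|w|^2)^2}{4\e^2}.
\]
The function $Q$ is smooth. On $\Omega$ we assume that $\nabla Q$ has compact support, which gives $Q_\e\to Q$ in $C^2$ \cite{KMS}. On $\T^2$ we work directly with \eqref{e:w} and assume that $Q_\e$ is smooth and tends to $Q$ in $C^1$. There ``$Q=0$'' means $a\equiv1$.

Small dipoles travel along the geodesics of the metric
\[
g=e^{-2Q}|dx|^2 .
\]
We call $(\Omega,g)$ \emph{simple} if $\p\Omega$ has positive curvature and any two points of $\overline\Omega$ are joined by a unique geodesic, which has no conjugate points. Positive curvature suffices when $Q$ is zero or small in $C^3$. We write $L(x,y)$ for the $g$-distance.

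\subsection{Conservation Laws}

Let
\[
j=(iw,\nabla w),\qquad J=\tfrac12\curl j,\qquad V=(i\p_tw,\nabla w).
\]
Solutions of \eqref{e:w} satisfy
\begin{align}
\frac{d}{dt}E_\e(w)&=-\kappa\int a|\p_tw|^2,\label{e:energy}\\
\dv j&=\kappa(iw,\p_tw)+\tfrac12\p_t|w|^2-a^{-1}\nabla a\cdot j,\label{e:mass}\\
\p_tj&=2V+\nabla(iw,\p_tw),\qquad \p_tJ=\curl V.\label{e:jJ}
\end{align}
For a divergence-free field $Y$ on $\T^2$, pairing \eqref{e:w} with $Y\cdot\nabla w$ gives
\begin{equation}\label{e:mom}
\begin{split}
\int Y\cdot V=\int&-\nabla Y:(\nabla w\otimes\nabla w)+a^{-1}(Y\cdot\nabla w,\nabla a\cdot\nabla w)\\
&+(Y\cdot\nabla a)\Pi-\kappa(\p_tw,Y\cdot\nabla w).
\end{split}
\end{equation}

\subsection{Weak Topology}

The norm $\|\cdot\|_{\Wdot}$ is dual to the $1$-Lipschitz functions, which on $\Omega$ are required to vanish at the boundary. A dipole of size $\delta$, or a vortex at distance $\delta$ from $\p\Omega$, has norm $O(\delta)$. If $E_\e(w_\e)\le M\lambda$, then $J(w_\e)$ is precompact in this norm, and its limits are finite sums $\pi\sum d_k\delta_{\xi_k}$ with $d_k\in\Z$ \cite{JSon}.

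\subsection{Energy Expansion}

On $\Omega$ let $G(x,y)$ be the Dirichlet Green function with singularity $\log|x-y|$, and let $\varrho$ be the conformal radius. The function $\varrho$ is smooth on $\overline\Omega$, with $\varrho=0$ and $|\nabla\varrho|=2$ on $\p\Omega$. For distinct points $z_1,\dots,z_N$ with degrees $d_k=\pm1$, set
\[
W(z)=-\pi\sum_{j\ne k}d_jd_kG(z_j,z_k)+\pi\sum_k\log\varrho(z_k).
\]
On $\T^2$ we require $\sum d_k=0$ and lift the points to $\R^2$. With $G$ even, $\Delta G=2\pi(\delta_0-1)$ and $G(x)=\log|x|+o(1)$ near $0$, set
\[
W(z)=-\pi\sum_{j\ne k}d_jd_kG(z_j-z_k)+2\pi^2\Big|\sum_kd_kz_k\Big|^2 .
\]
The last term is the energy of the mean current $-2\pi i\sum d_kz_k$. In both cases the point vortex law is
\begin{equation}\label{e:ode}
i\pi d_k\dot z_k=-\nabla_kH(z),\qquad H(z)=W(z)+\pi\sum_kQ(z_k).
\end{equation}
We use the following known result, in which $\gamma_0$ is the core constant of \cite{BBH}.

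\begin{thmA}
Let $\kappa=0$, and on $\T^2$ let $Q=0$. Let $z$ be a solution of \eqref{e:ode} on $[0,T]$ without collisions. There are data $w_\e^0$ with
\[
J(w^0_\e)\to\pi\sum d_k\delta_{z_k(0)},\qquad E_\e(w_\e^0)=N(\pi\lambda+\gamma_0)+H(z(0))+o(1),
\]
and, on $\T^2$, $\int j(w_\e^0)\to-2\pi i\sum d_kz_k(0)$. For such data $J(w_\e(t))\to\pi\sum d_k\delta_{z_k(t)}$ in $\Wdot$, uniformly on $[0,T]$.
\end{thmA}

On $\Omega$ this is \cite[Theorem 1]{KMS}, in our sign conventions, continued up to the first collision as at the end of its proof. For $Q=0$ see also \cite{LX,JSp}. On $\T^2$ it is due to Colliander--Jerrard \cite{CJ}, and to Zhu--Bao--Jian \cite{ZBJ} when the mean current is not zero.

\subsection{Discussion}

For data of bounded excess energy, Colliander--Jerrard \cite{CJ} and Lin--Xin \cite{LX} showed that the vortices move on Lipschitz paths. They identified the paths under further assumptions, which remove a defect measure from the stress. Later work treats the plane \cite{BJS}, rates of convergence \cite{JSp}, backgrounds of order one \cite{JSm} and higher-order expansions \cite{DJM}, always for prepared data. We know of no earlier example in which the law fails.

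With dissipation more is known. Bethuel--Orlandi--Smets \cite{BOS1,BOS2} and Serfaty \cite{S} followed the heat flow from unprepared data and through collisions. For damping $\kappa\sim1/\lambda$, well-prepared data were treated in \cite{Mi,KMMS1} and data with excess energy in \cite{KMMS2}. In that regime friction appears in the limiting ODE.

Our construction borrows several ideas. The scattering of a dipole by a vortex was computed by Gr\"obli and Aref, see \cite{A}, and the geodesic motion of small dipoles goes back to Kimura \cite{Ki}. A fast messenger that shuttles between slow bodies appears in celestial mechanics, for example in \cite{X}, and chains of near collisions are shadowed in \cite{BM}. Rapid switching between forces is the Filippov--Wa\.zewski relaxation of control theory. Vortices that appear from nothing recall the Euler flows of Scheffer and Shnirelman \cite{Sh} and the vortex bursts of \cite{GP}.

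\subsection{Results}

A \emph{motion} is a finite family of nonzero integers $d_k$ and Lipschitz paths $\xi_k:[0,T]\to\Omega$ such that two vortices of the same sign never occupy the same point. On $\T^2$ the paths are lifted to $\R^2$ and $\sum d_k=0$. Vortices of opposite signs may meet, stay together and separate, so a motion can include creation and annihilation. We call a motion \emph{attainable} if there are solutions $w_\e$ of \eqref{e:w} and a constant $M$ such that $E_\e(w_\e(0))\le M\lambda$ for small $\e$ and
\begin{equation}\label{e:conv}
\sup_{0\le t\le T}\Big\|J(w_\e(t))-\pi\sum_kd_k\delta_{\xi_k(t)}\Big\|_{\Wdot}\to0 .
\end{equation}
Our main result concerns the undamped equation.

\begin{thm}\label{t:domain}
Let $\kappa=0$. Suppose that $(\Omega,g)$ is simple and that $\Omega$ is not a disc. Then every motion is attainable.
\end{thm}

For example, a single vortex can trace any Lipschitz curve. A solution whose limiting vorticity vanishes near $t=0$ can produce a vortex pair, carry it around the domain and annihilate it. Some asymmetry is necessary, since in the unit disc with $Q=0$ the angular momentum $\int(1-|x|^2)J$ is conserved.

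A single hidden dipole already changes the law.

\begin{cor}\label{c:one}
Let $\kappa=0$ and let $(\Omega,g)$ be simple, possibly a disc. Let $d_1,d_2\in\{\pm1\}$, and let $\xi$ solve
\[
i\pi d_k\dot\xi_k=-\nabla_k\big(H(\xi)-2\pi\log L(\xi_1,\xi_2)\big),\qquad k=1,2,
\]
on $[0,T]$ without collisions. Then $\xi$ is attainable with $E_\e\le4\pi\lambda$.
\end{cor}

When $Q=0$, the new term doubles the direct interaction of two equal vortices and cancels that of two opposite ones.

On the torus we also consider \emph{weak damping}, by which we mean
\begin{equation}\label{e:weak}
\kappa\lambda^2\to0\qquad\text{and}\qquad\kappa\ge\e^\beta\quad\text{for some }\beta\in(0,2).
\end{equation}

\begin{thm}\label{t:torus}
On $\T^2$ let $Q=0$, and let $\kappa$ be zero or satisfy \eqref{e:weak}. A motion is attainable if and only if $\sum d_k\xi_k$ is constant. In that case one can arrange that $\int j(w_\e(0))\to-2\pi i\sum d_k\xi_k(0)$. If moreover the motion consists of $n$ distinct vortices of degree $\pm1$ and
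\begin{equation}\label{e:small}
\sum_k\big|i\pi d_k\dot\xi_k+\nabla_kW(\xi)\big|\le\tfrac12\qquad\text{for a.e. }t,
\end{equation}
then one can take $E_\e\le\pi(n+2)\lambda$.
\end{thm}

Below this energy, weak damping restores the conservative law, with no preparation of the cores or of the phase.

\begin{thm}\label{t:damped}
On $\T^2$ let $Q$ be arbitrary and let $\kappa$ satisfy \eqref{e:weak}. Let $\xi$ be a solution of \eqref{e:ode} on $[0,T]$ with $n$ vortices of degree $\pm1$ and no collisions. Suppose that
\[
J(w_\e(0))\to\pi\sum d_k\delta_{\xi_k(0)},\qquad\int j(w_\e(0))\to-2\pi i\sum d_k\xi_k(0),
\]
and that
\[
\limsup_{\e\to0}\lambda^{-1}E_\e(w_\e(0))<\pi(n+2-\beta).
\]
Then \eqref{e:conv} holds.
\end{thm}

\begin{rem}
For $\kappa=\lambda^{-3}$ any $\beta>0$ is allowed. With $Q=0$, Theorems \ref{t:torus} and \ref{t:damped} then show that $2\pi\lambda$ is the exact threshold for the excess energy. We do not determine the threshold for $\kappa=0$, where we prove only that it is at most $2\pi\lambda$. Nor do we claim that $\pi(2-\beta)$ is sharp for $\kappa=\e^\beta$.
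\end{rem}

Sections \ref{s:scatter} and \ref{s:hidden} construct the hidden dipoles. Section \ref{s:proofs} proves Theorems \ref{t:domain} and \ref{t:torus}. Section \ref{s:damped} is independent of these and proves Theorem \ref{t:damped}, using elliptic estimates from the Appendix.

\section{Dipole Scattering}\label{s:scatter}

We need to know that a vortex can send an incoming dipole in any direction. Consider the planar system
\[
\dot z_k=-2i\sum_{l\ne k}d_l\frac{z_k-z_l}{|z_k-z_l|^2},
\]
with vortices of degrees $\pm1$ at $c\pm q/2$ and a third of degree $d=\pm1$ at $z$. The direction of travel of the dipole and its shifted impact parameter are
\begin{equation}\label{e:ell}
\tau=\frac{iq}{|q|},\qquad\ell=\frac12-d\,\frac{(c-z)\cdot q}{|q|^2}.
\end{equation}
For $\ell>\frac12$ put
\[
\Theta(\ell)=\int_{\ell^2}^\infty\frac{\ell(s+2\ell)\,ds}{s\sqrt{s-\ell^2}\,\sqrt{(s+2\ell)^2-4s}} .
\]
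Since
\[
(s+2\ell)^2-4s=(s-1)^2+(4\ell-2)s+4\ell^2-1,
\]
the function $\Theta$ is finite and continuous, and it tends to $\infty$ as $\ell\downarrow\frac12$ by Fatou's lemma. It tends to $\pi$ as $\ell\to\infty$. We fix a compact interval $I\subset(\frac12,\infty)$ at whose endpoints $\Theta$ equals $5\pi$ and $2\pi$.

\begin{lem}\label{l:scatter}
Suppose that initially $\ell\in I$, $K\le|c-z|/|q|\le2K$ and $(c-z)\cdot\tau<0$, with $K$ large. Then there is no collision, and within a time $C_K|q|^2$ the ratio $|c-z|/|q|$ crosses the value $K$ with positive derivative. At that time $(c-z)\cdot\tau\ge\frac12|c-z|$. Moreover $|q|$ has been multiplied by $1+o(1)$, and $\tau$ by
\[
\exp\big(-id(\Theta(\ell)-\pi)+o(1)\big),
\]
where $\ell$ is the initial value and $o(1)\to0$ uniformly as $K\to\infty$. The vector $dz+q$ is conserved.
\end{lem}

\begin{proof}
Complex conjugation combined with a change of all signs preserves the system, so we may take $d=1$. The impulse $z+q$ is conserved, and we translate it to zero. Write $z_1=c+q/2$ and $z_2=z=-q$. The negative vortex is then at $z_1+z_2$.

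Conservation of energy and angular momentum says that $|z_1||z_2|/|z_1-z_2|$ and $z_1\cdot z_2$ are constant. Initially they equal $|q|(1+O(1/K))$ and $\ell|q|^2$. We rescale so that the first is $1$, and call the second $\ell$, which changes $\ell$ by $O(1/K)$. Put
\[
\zeta=z_1-z_2,\qquad s=|\zeta|^2,\qquad r_k=|z_k|^2,\qquad z_1\bar z_2=\ell+iA .
\]
Then $r_1r_2=s$ and $r_1+r_2=s+2\ell$. Hence
\[
A^2=s-\ell^2,\qquad(r_1-r_2)^2=(s+2\ell)^2-4s>0 .
\]
In particular $s\ge\ell^2$ and $r_1>r_2\ge s/(s+2\ell)$, so there is no collision. Also $r_2\to1$ as $s\to\infty$.

The equations give $\dot\zeta\bar\zeta=-2i(z_2\bar z_1/r_2+z_1\bar z_2/r_1)$, that is,
\[
\dot s=\frac{4A(r_2-r_1)}{s},\qquad\frac{d}{dt}\arg\zeta=-\frac{2\ell(s+2\ell)}{s^2}.
\]
Thus $\dot s^2$ is a smooth function of $s\ge\ell^2$ whose only zero is a simple one at $\ell^2$. So $s$ decreases from $\infty$ to $\ell^2$ and returns to $\infty$, while $\arg\zeta$ decreases by $\Theta(\ell)$.

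For large $s$, the ratio $|c-z|/|q|$ is asymptotic to $\sqrt s$ and increasing in $s$, and $\tau=\mp\zeta/|\zeta|+O(s^{-1/2})$ on the incoming and outgoing branches. The tails of the integral defining $\Theta$ are uniformly small, and the lemma follows.
\end{proof}

\section{Forces Exerted by Hidden Dipoles}\label{s:hidden}

In this section and the next, either $(\Omega,g)$ is simple or we are on $\T^2$ with $Q=0$. An \emph{arc} is a geodesic segment of positive length from one vortex to another. On $\T^2$ its ends may coincide. An arc $\gamma$ has no conjugate points, so it extends to a smooth family $\gamma(z)$ with length $L_\gamma(z)$. If it leaves $z_j$ in the unit direction $\nu_-$ and reaches $z_k$ in the unit direction $\nu_+$, then
\begin{equation}\label{e:gradL}
\nabla_jL_\gamma=-e^{-Q(z_j)}\nu_-,\qquad\nabla_kL_\gamma=e^{-Q(z_k)}\nu_+ .
\end{equation}
When $j=k$ the two terms are added. An arc is \emph{clear} if no vortex lies in its interior, and this is an open condition on $z$.

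The following is the key step.

\begin{prop}\label{p:hidden}
Let $z$ be a solution without collisions on $[0,T]$, with $N$ vortices of degree $\pm1$, of
\begin{equation}\label{e:relaxed}
i\pi d_k\dot z_k=-\nabla_kH(z)+2\pi\sum_\gamma\theta_\gamma(t)\nabla_k\log L_\gamma(z).
\end{equation}
Here the sum is over finitely many arcs, the $\theta_\gamma\ge0$ are measurable, and $\sum_\gamma\theta_\gamma\equiv M$ is a positive integer. Then for every $\mu>0$ there is a solution of \eqref{e:ode} on $[0,T]$, with $N+2M$ vortices, no collisions and $H\le-1/\mu$, such that the first $N$ vortices stay within $\mu$ of $z$ and the others form $M$ dipoles of size at most $\mu$.
\end{prop}

We first treat one dipole with a prescribed itinerary.

\begin{lem}\label{l:shadow}
Let $U(t,z)$ be smooth and let $0=t_0<\dots<t_b=T$. Let $\gamma_1,\dots,\gamma_b$ be arcs, each starting at the vortex where the previous one ends. Let $\bar z$ be a continuous path without collisions which on $[t_{i-1},t_i]$ solves \eqref{e:ode} with Hamiltonian $H+U-2\pi\log L_{\gamma_i}$, and suppose that $\gamma_i(\bar z(t))$ is clear on that closed interval.

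Then for every $\mu>0$ there is a solution without collisions for the Hamiltonian $H+U$, with two additional vortices of opposite degrees, such that the original vortices stay within $\mu$ of $\bar z$ and the new ones within $\mu$ of each other. Initially $H\le-1/\mu$.
\end{lem}

\begin{proof}
Write the new vortices as $c\pm q/2$, define $\tau$ by \eqref{e:ell}, and put $\delta=|q|e^{Q(c)}$. The initial value $\delta_0$ of $\delta$ will be small and $K$ will be large. Here $o(1)$ denotes a quantity that vanishes when first $\delta_0\to0$ and then $K\to\infty$. We prolong $U$ and the last interval slightly beyond $T$.

The dipole will fly back and forth along $\gamma_1$, then along $\gamma_2$, and so on. We call each flight a \emph{leg}. In Steps 1--4 we assume that
\begin{equation}\label{e:boot}
\begin{gathered}
|z-\bar z|\le\mu,\qquad C^{-1}\le\delta/\delta_0\le C\ \text{ at the start of each leg},\\
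\gamma_i\text{ is used only within time $\mu$ of }[t_{i-1},t_i],\\
\text{all solutions under consideration start a given leg within time $\mu$ of each other.}
\end{gathered}
\end{equation}
We take $\mu$ so small that the arcs in use are uniformly clear. Step 5 verifies \eqref{e:boot}.

A \emph{departure} from $z_j$ is a time and a state at which $|c-z_j|=K|q|$ and $(c-z_j)\cdot\tau\ge\frac12|c-z_j|$. Let $\gamma$ be the next arc to be traversed, from $z_j$ to $z_k$, and let $\alpha$ be the angle between $\tau$ and its initial direction. A \emph{fan} for $\gamma$ is a continuous family of departures, indexed by a compact interval, on which $\alpha$ stays in $[-\alpha_0,\alpha_0]$ and takes both extreme values. The small constant $\alpha_0$ is fixed in Step 1. At $t=0$ we take a fan for $\gamma_1$ with $z=\bar z(0)$ and $\delta=\delta_0$.

\smallskip
1. We first follow the dipole in flight. Let $r$ be the distance from $c$ to the other vortices. While $r\gg|q|$ and $c$ stays in a compact subset of the domain,
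\begin{equation}\label{e:flight}
\dot c=\frac{2\tau}{|q|}+O\Big(\frac1r\Big),\qquad i\dot q=-2\nabla Q(c)+O\Big(\frac{|q|}{r^2}\Big),
\end{equation}
and the dipole contributes $O(|q|/r^2)$ to each $\dot z_l$. Without the error terms, \eqref{e:flight} is the Hamiltonian system for $2\log|q|+2Q(c)$ in the variables $(c,iq)$. It keeps $\delta$ constant and moves $c$ along a geodesic at $g$-speed $2/\delta$. In terms of Euclidean arclength $s$, the errors are $O(\delta/r)$ in $dc/ds$ and $O(\delta/r^2)$ in $d\log q/ds$.

Let $\gamma^\alpha$ be the geodesic that leaves $z_j$ at angle $\alpha$ to $\gamma$. Choose $\alpha_0$ so small that, for $|\alpha|\le\alpha_0$, these geodesics stay in a thin tube around $\gamma$ and cross the line through $z_k$ normal to $\nu_+$ in a direction close to $\nu_+$. As there are no conjugate points, we may also assume that the signed distance of the crossing point from $z_k$ is comparable to $\alpha$.

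We stop the flight at the \emph{arrival}, the first time on the last part of the tube at which $(c-z_k)\cdot\nu_+=-K|q|$. As long as the path stays $C^1$-close to $\gamma^\alpha$, we have $r\ge C^{-1}(K\delta+s)$ near its start. The same bound holds near its end, with $s$ measured back from the arrival, and $r\ge C^{-1}$ in between. Hence
\begin{equation}\label{e:tail}
\int\frac{\delta}{r^2}\,ds=O(1/K),\qquad\int\frac\delta r\,ds=o(1).
\end{equation}
By Gronwall's lemma and continuity, the path stays within $o(1)$ of $\gamma^\alpha$ in $C^1$ up to the arrival, and $\delta$ changes by a factor $1+o(1)$. The $s$-derivative of $(c-z_k)\cdot\nu_+ +K|q|$ at the arrival is $\tau\cdot\nu_++o(1)>0$. So the arrival depends continuously on the parameter of the fan.

\smallskip
2. Next we aim at $z_k$. Evaluate the quantity $\ell$ of \eqref{e:ell}, with $z=z_k$ and $d=d_k$, at the arrival. For $\alpha=\pm\alpha_0$ the dipole passes on opposite sides of $z_k$ at a distance of order $\alpha_0$. Thus $\ell$ takes values of both signs and of size $\alpha_0/\delta$. By the intermediate value theorem there is a subinterval of parameters on which $\ell$ stays in $I$ and takes both extreme values.

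On this subinterval the lateral distance from $z_k$ is $O(K\delta)$. By Step 1 it follows that
\begin{equation}\label{e:aim}
\alpha=o(1),\qquad\tau=\nu_++o(1)\ \text{ at the arrival}.
\end{equation}
Since $\ell$ is bounded, the hypotheses of Lemma \ref{l:scatter} hold at the arrival.

\smallskip
3. Rescale space around $z_k$ by $|q|$ and time by $|q|^2$. For fixed $K$ the equations for the three nearby vortices converge, as $\delta_0\to0$, to the planar system of Section \ref{s:scatter}. By Lemma \ref{l:scatter}, the dipole reaches a departure from $z_k$ after a time $O_K(\delta^2)$, and this departure depends continuously on the parameter.

Along the subinterval the outgoing direction turns through an angle $3\pi+o(1)$. By \eqref{e:boot}, the directions $\nu_+$ and the initial directions of the next arc vary little there. A further subinterval is therefore a fan for the next arc, whatever that arc is. By induction, any prescribed finite sequence of legs is followed by the solutions in a nonempty compact interval of parameters.

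\smallskip
4. We now compute the effect on $z$. By \eqref{e:aim}, a completed leg along $\gamma$ lasts
\begin{equation}\label{e:duration}
\tfrac12\delta L_\gamma(1+o(1)).
\end{equation}
During the flight the dipole displaces each $z_l$ by $O(\delta/K)$, by \eqref{e:tail}. During the scattering at $z_k$ the vector $d_kz_k+q$ changes by $O_K(\delta^2)$. So $i\pi d_kz_k$ changes by
\[
\pi(iq)_{\rm in}-\pi(iq)_{\rm out}+O_K(\delta^2).
\]
Assign the first term to the leg that ends and the second to the leg that begins. By \eqref{e:gradL} and \eqref{e:aim}, a completed leg then contributes $\pi\delta(\nabla L_\gamma+o(1))$ to the vector $(i\pi d_lz_l)_l$. This is its duration \eqref{e:duration} times $2\pi\nabla\log L_\gamma+o(1)$. The motion within the current leg is $O_K(\delta)$. Summing over the legs, we obtain
\begin{equation}\label{e:balance}
i\pi d_l\big(z_l(t)-z_l(0)\big)=-\int_0^t\nabla_l\big(H+U-2\pi\log L_{\gamma(t')}\big)(t',z(t'))\,dt'+o(1),
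\end{equation}
where $\gamma(t')$ is the arc in use and $H$ refers to the original vortices.

At a departure, the Hamiltonian of all the vortices is $H(z)+U+2\pi\log\delta+o(1)$. Its time derivative is $\p_tU$. At departures we therefore have
\begin{equation}\label{e:size}
2\pi\log\frac{\delta}{\delta_0}=-\Big[(H+U)(t',z(t'))\Big]_0^t+\int_0^t\p_tU(t',z(t'))\,dt'+o(1).
\end{equation}

\smallskip
5. It remains to choose the number of legs. Define $\bar\delta(t)$ by letting $2\pi\log\bar\delta(t)$ be the right side of \eqref{e:size}, with $\bar z$ in place of $z$ and no error term. We use $m_i$ legs along $\gamma_i$, where $m_i$ is an odd integer nearest to
\[
\frac2{\delta_0}\int_{t_{i-1}}^{t_i}\frac{dt}{\bar\delta(t)L_{\gamma_i}(\bar z(t))}.
\]
Suppose that the dipole starts on $\gamma_i$ at time $t_{i-1}+o(1)$ and that $z=\bar z+o(1)$ until then. By \eqref{e:balance} and Gronwall's lemma, $z$ stays within $o(1)$ of the solution of the $i$-th system. Then \eqref{e:size} gives $\delta=\delta_0\bar\delta(1+o(1))$. By \eqref{e:duration}, the starting time of each leg is determined up to $o(1)$ by its number, and the $m_i$ legs end at time $t_i+o(1)$.

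By induction on $i$, and on the legs, the bounds \eqref{e:boot} hold with room to spare. Any parameter in the final interval gives the required solution. Its initial value of $H$ is $2\pi\log\delta_0+O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:hidden}]
Mollifying the $\theta_\gamma$ in time preserves their sum and changes $z$ arbitrarily little, so we assume that they are smooth. Put
\[
U=-\frac{2\pi}{M}\sum_\gamma\theta_\gamma(t)\log L_\gamma .
\]
Then $z$ solves the system with Hamiltonian $H+MU$. It suffices to show that a solution for $H+lU$, possibly containing further vortices on which $U$ does not depend, can be approximated by a solution for $H+(l-1)U$ with one more dipole. We then apply this for $l=M,\dots,1$.

\smallskip
1. Fix a point $(t_0,z_0)$ near the given solution. If an arc $\gamma$ is not clear at $z_0$, cut it at the vortices it meets into clear arcs $\gamma'$. By \eqref{e:gradL} the contributions at the cuts cancel, so at $z_0$
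\[
\nabla\log L_\gamma=\sum_{\gamma'}\frac{L_{\gamma'}}{L_\gamma}\,\nabla\log L_{\gamma'},\qquad\sum_{\gamma'}\frac{L_{\gamma'}}{L_\gamma}=1 .
\]
Thus $-\nabla U(t_0,z_0)$ is a convex combination of the forces $2\pi\nabla\log L_{\gamma'}$ of clear arcs.

Any two vortices are joined by a chain of clear arcs. We can therefore include all these arcs in a closed walk of clear arcs based at the first vortex. Give small positive weights to the added arcs. For any $\mu'>0$ we obtain a closed walk with positive weights of sum one, whose average force is within $\mu'$ of $-\nabla U$. This bound, and the clearness of the arcs, persist in a neighbourhood of $(t_0,z_0)$.

\smallskip
2. Cover a compact tube around the given solution by finitely many such neighbourhoods, and choose a time step $\Delta t$ much smaller than a Lebesgue number of the cover. We define $\bar z$ one step at a time, starting from the given initial point. In each step we choose a neighbourhood that contains the current point with a margin. We then run through its walk, solving for the Hamiltonian $H+(l-1)U-2\pi\log L_{\gamma'}$ during the fraction of $\Delta t$ given by the weight of $\gamma'$.

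Over one step, the impulse of the arcs differs from that of $-\nabla U$ by at most $\mu'\Delta t+o(\Delta t)$. By Gronwall's lemma, $\bar z$ stays within $C\mu'+o_{\Delta t}(1)$ of the given solution, where $C$ does not depend on $\mu'$. In particular it stays in the tube. Lemma \ref{l:shadow}, applied to $\bar z$ with potential $(l-1)U$, completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{t:domain} and \ref{t:torus}}\label{s:proofs}

\subsection{Two Reductions}

\begin{lem}\label{l:diag}
Let $\xi$ be a motion. Suppose that there are $N$ and $M$ such that, for every $\mu>0$, some solution $z$ as in Proposition \ref{p:hidden} has vorticity $\sum d_k\delta_{z_k(t)}$ within $\mu$ of that of $\xi$ in $\Wdot$, uniformly in $t$. Then $\xi$ is attainable with $E_\e\le\pi(N+2M)\lambda$.
\end{lem}

\begin{proof}
Proposition \ref{p:hidden} gives a solution of \eqref{e:ode} with $N+2M$ vortices and $H\le-1/\mu$, whose vorticity is within $C\mu$ of that of $\xi$. Take the data of Theorem A for this solution. For $\mu$ small and $\e<\e(\mu)$, their energy is at most $\pi(N+2M)\lambda$.

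After decreasing $\e(\mu)$, the left side of \eqref{e:conv} is at most $C\mu$. This follows from Theorem A if $\kappa=0$, and from Theorem \ref{t:damped} under \eqref{e:weak}. Now let $\mu$ tend to zero slowly with $\e$. On $\T^2$ the mean current converges as well, provided that $\sum d_kz_k(0)\to\sum d_k\xi_k(0)$.
\end{proof}

Corollary \ref{c:one} is the case $N=2$, $M=1$, with a single arc.

\begin{lem}\label{l:unit}
Let $\xi$ be a motion and let $N=\sum|d_k|$. There is a constant $C_0$ with the following property. For every $\mu>0$ there is a smooth path $z$ of $N$ distinct vortices of degree $\pm1$, contained in a compact set independent of $\mu$, whose vorticity is within $\mu$ of that of $\xi$, and such that
\begin{equation}\label{e:need}
i\pi d_k\dot z_k+\nabla_kH(z)=2\pi\sum_\gamma\chi_\gamma(t)\nabla_k\log L_\gamma+F_k(t),\qquad|F_k|\le C_0 .
\end{equation}
The $\chi_\gamma\ge0$ are continuous and $\sum\chi_\gamma\le N^2$. On $\T^2$, if $\sum d_k\xi_k$ is constant, then $\sum d_kz_k$ is a constant within $\mu$ of it, and $\sum F_k=0$.
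\end{lem}

\begin{proof}
Mollify the paths. Then translate all those of positive degree by a small vector, chosen outside the null set traced by the differences of paths of opposite signs. Now no two paths meet. Their speeds, and the reciprocal distances between paths of the same sign, are bounded independently of $\mu$.

Replace each vortex with $|d_k|\ge2$ by $|d_k|$ unit vortices at
\[
\xi_k+\rho\exp\Big(\frac{2\pi il}{|d_k|}-i\operatorname{sgn}(d_k)\frac{|d_k|-1}{\rho^2}\,t\Big),\qquad1\le l\le|d_k|,
\]
with $\rho$ small. This polygon rotates at its natural rate, so its internal singular forces cancel the rotational part of $i\pi d_k\dot z_k$.

The only unbounded terms left in \eqref{e:need} are the gradients of $2\pi\log|z_j-z_k|$ for nearby vortices of opposite signs. Such a term differs by a bounded amount from $2\pi\nabla\log L_\gamma$, where $\gamma$ is the shortest arc between them. We let $\chi_\gamma$ be a cutoff that equals $1$ when the two vortices are close. The last assertion holds because $W$ and $L_\gamma$ are translation invariant on $\T^2$.
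\end{proof}

\subsection{The Torus}

\begin{proof}[Proof of Theorem \ref{t:torus}]
1. The arcs from $z_1$ to $z_k$ correspond to the vectors $v\in z_k-z_1+\Z^2$. Such an arc exerts the force $2\pi v/|v|^2$ on $z_k$ and the opposite force on $z_1$. Choose one $v$ in each of the unit squares centred at $(\pm2,0)$ and $(0,\pm2)$. For every unit vector $\nu$, one of the four satisfies $v\cdot\nu\ge1/\sqrt2$ and $|v|^2\le13/2$. So the convex hull of the four forces contains the disc of radius $\frac12$.

Consequently any forces $F_k$ with $\sum F_k=0$ are produced by nonnegative weights of total at most $2\sum|F_k|$, and the weights can be chosen measurably in $t$. A closed arc has constant length and exerts no force. We use one to raise the total weight to any larger value.

Under \eqref{e:small}, the path $\xi$ itself thus solves \eqref{e:relaxed} with $M=1$. For a general motion with $\sum d_k\xi_k$ constant, the paths of Lemma \ref{l:unit} solve \eqref{e:relaxed} with any integer $M\ge N^2+2NC_0$. Lemma \ref{l:diag} applies in both cases.

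\smallskip
2. Conversely, let $\xi$ be attainable. By \eqref{e:jJ}, \eqref{e:mom} and \eqref{e:energy}, the mean current $\int j$ changes by $O(\sqrt\kappa\,\lambda)=o(1)$ on $[0,T]$.

Fix $t$ and let $f_\e(x_2)=\int j_1\,dx_1$. Since $f_\e'=-2\int J\,dx_1$, the convergence \eqref{e:conv} shows that $f_\e$ is, up to a constant $c_\e$, close in $L^1(0,1)$ to the step function $-2\pi\sum d_k\mathbf 1_{\{x_2>\xi_{k,2}\}}$. Here the $\xi_{k,2}$ are reduced modulo $1$. On at least half of the horizontal lines the energy is $O(\lambda)$. On those lines $|w|$ is uniformly close to $1$ and $f_\e\in2\pi\Z+O(\e\lambda)$. Hence $c_\e\in2\pi\Z+o(1)$.

Integrating, and arguing in the same way for $j_2$, we find
\[
\int j+2\pi i\sum d_k\xi_k(t)\in2\pi\Z^2+o(1).
\]
So $\sum d_k\xi_k$ is constant modulo $\Z^2$. It is continuous, hence constant.
\end{proof}

\subsection{Anchors at the Boundary}

In $\Omega$ the arcs between the given vortices only push them apart. To push in other directions we add $m$ vortices $y_1,\dots,y_m$ of degree $+1$ near $\p\Omega$, where they are invisible. These anchors run rapidly along the wall. A normal force on an anchor only perturbs its speed, but a tangential force changes its distance from the wall and must be controlled.

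Let $s$ be arclength on $\p\Omega$, oriented along $i\nabla\varrho$ and extended to a collar by projection. Write $s_i=s(y_i)$ and $\varrho_i=\varrho(y_i)$, and fix a compact set $\mathcal K\subset\Omega$. We call $(z,y)$ \emph{admissible} if
\[
z\in\mathcal K^N,\qquad0\le\varrho_i\le h_0,\qquad\frac{|\p\Omega|}{2m}\le s_{i+1}-s_i\le\frac{2|\p\Omega|}{m},
\]
with the $y_i$ going once around the boundary. We use all arcs that join two anchors or join an anchor to some $z_k$.

For weights $\theta$ on these arcs, let $\Phi_k$ and $\Psi_i$ be the resulting forces on $z_k$ and $y_i$ in \eqref{e:relaxed}. Define the linear map
\[
\mathcal A\theta=\Big((\Phi_k)_k,\ \big(\pi^{-1}\,i\nabla\varrho(y_i)\cdot\Psi_i\big)_i\Big)\in\C^N\times\R^m .
\]

\begin{lem}\label{l:statics}
Suppose that $\Omega$ is not a disc. If $m$ is large and $h_0$ is small, then on the set of admissible configurations $\mathcal A$ has a continuous right inverse $\mathcal B$. There are also continuous weights $\theta^0_\gamma>0$ with $\sum\theta^0_\gamma=1$ and $\mathcal A\theta^0=0$.
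\end{lem}

\begin{proof}
1. We claim that $\mathcal A$ maps the nonnegative weights onto $\C^N\times\R^m$. This is an open condition, so by compactness we may assume that all $\varrho_i=0$.

If the claim fails, there is a nonzero $((A_k),(v_i))$ whose scalar product with every column of $\mathcal A$ is nonnegative. After rescaling the $v_i$, this says that no arc gets shorter, to first order, when $z_k$ moves with velocity $A_k$ and $y_i$ moves along the boundary with speed $v_i$. Writing $L(s,s')$ for the distance between boundary points, we have in particular
\begin{equation}\label{e:expand}
\p_sL(s_i,s_j)v_i+\p_{s'}L(s_i,s_j)v_j\ge0\qquad\text{for }i\ne j .
\end{equation}

Suppose that $v\ne0$, and normalize so that $\max|v_i|=1$. Since $Q$ equals a constant $Q_b$ near $\p\Omega$, short arcs there are straight chords. So \eqref{e:expand} for neighbours gives $v_{i+1}\ge v_i-Cm^{-2}$. Going around the boundary, we see that all the $v_i$ are within $C/m$ of the same number $\pm1$.

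On the other hand, if $k(s)$ is the curvature of $\p\Omega$, then
\[
L(s,s+\sigma)=e^{-Q_b}\big(\sigma-\tfrac1{24}k(s)^2\sigma^3+O(\sigma^4)\big).
\]
As $k$ is not constant, this is a nonconstant periodic function of $s$ for some small fixed $\sigma$. Hence $(\p_s+\p_{s'})L$ takes both signs, which contradicts \eqref{e:expand} for large $m$.

Thus $v=0$, and $\nabla_xL(z_k,y_i)\cdot A_k\ge0$ for all $i$ and $k$. The metric is simple, so every geodesic from $z_k$ reaches the boundary. For large $m$ the directions of the vectors $\nabla_xL(z_k,y_i)$ therefore lie in no closed half-plane, uniformly for $z_k\in\mathcal K$. So $A_k=0$, and the claim follows.

\smallskip
2. Take $\mathcal B=\mathcal A^T(\mathcal A\mathcal A^T)^{-1}$. At a given configuration, let $\mathbf 1$ be the vector of unit weights and choose $\theta'\ge0$ with $\mathcal A\theta'=-\mathcal A\mathbf 1$. Then $\theta=\mathbf 1+\theta'$ is positive and lies in the kernel. The weights $\theta-\mathcal B\mathcal A\theta$ have the same two properties at nearby configurations. A partition of unity and a normalization give $\theta^0$.
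\end{proof}

\begin{proof}[Proof of Theorem \ref{t:domain}]
Take $z$ from Lemma \ref{l:unit}, with values in $\mathcal K$, and $m$, $h_0$ from Lemma \ref{l:statics}. We choose the weights by feedback so that $z$ is unchanged and the anchors keep their places.

\smallskip
1. The anchors add to $H$ the terms $\pi\log\varrho_i$, a constant, and interaction terms. On admissible configurations each interaction term involving $y_i$ is $\varrho_i$ times a smooth function, because $G$ vanishes on the boundary. Hence the anchors change $\nabla_kH$ by a term $F'_k=O(\max\varrho_i)$. Their own equations in \eqref{e:relaxed} read
\[
\dot y_i=\frac{i\nabla\varrho}{\varrho_i}+\frac i\pi\nabla_{y_i}H_{\rm int}-\frac i\pi\Psi_i ,
\]
where $H_{\rm int}$ is the sum of the interaction terms. Therefore
\begin{equation}\label{e:anchor}
\dot\varrho_i=(\mathcal A\theta)_i+b_i,\qquad\dot s_i=\frac2{\varrho_i}+O(1+|\theta|),
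\end{equation}
where $b_i=O(\varrho_i)$ is a smooth function of $(z,y)$.

\smallskip
2. For a large $\Lambda$ and a small $h$, set
\[
e_i=s_i-\frac{2t}h-\frac im|\p\Omega|,\qquad k_i=\frac{\varrho_i-h}{h^2}-\frac\Lambda2e_i .
\]
In $e_i$ the factor $i/m$ refers to the index. We start from $e_i=k_i=0$. As long as
\begin{equation}\label{e:keep}
|e_i|\le\frac{|\p\Omega|}{4m},\qquad|k_i|\le1,
\end{equation}
the configuration is admissible for small $h$, and the vector
\[
\mathcal G=\big((F_k+F_k')_k,\ (-b_i-k_i)_i\big)
\]
has entries bounded by $C_0+2$. Put
\[
\theta=\mathcal B\mathcal G+\Big(M-\sum\chi_\gamma-\sum(\mathcal B\mathcal G)_\gamma\Big)\theta^0 .
\]
We fix an integer $M$, independent of $\mu$, $\Lambda$ and $h$, so large that these weights are positive. Together with the $\chi_\gamma$ they add up to $M$. By \eqref{e:need}, $z$ solves its equations in \eqref{e:relaxed}. The equations for $y$ have a continuous right side, and so a local solution.

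\smallskip
3. By \eqref{e:anchor} we have $\dot\varrho_i=-k_i$. Also
\[
\frac2{\varrho_i}-\frac2h=-\Lambda e_i-2k_i+O(h\Lambda^2).
\]
So for $h\le\Lambda^{-2}$,
\[
|\dot e_i+\Lambda e_i|\le C_1,\qquad\dot k_i=-\frac{k_i}{h^2}-\frac\Lambda2\dot e_i ,
\]
with $C_1$ independent of $\Lambda$ and $h$. It follows that $|e_i|\le C_1/\Lambda$, $|\dot e_i|\le2C_1$ and $|k_i|\le C_1\Lambda h^2$. Choosing $\Lambda$ large and then $h$ small improves \eqref{e:keep}, so the solution exists on $[0,T]$.

The anchors contribute $O(mh)$ to the vorticity in $\Wdot$. Since $N+m$ and $M$ do not depend on $\mu$, Lemma \ref{l:diag} finishes the proof.
\end{proof}

\section{Weak Damping and the Energy Threshold}\label{s:damped}

In this section we work on $\T^2$. Damping makes $\p_tw$ much smaller than $1/\e$ at most times, and such maps have a rigid structure. Let $\mathcal P$ be the orthogonal projection of vector fields onto the sum of constants and gradients. Let $G_\e$ be the average of $G$ over discs of radius $\e$. We write $w=|w|\hat w$ with $|\hat w|=1$.

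Given points $x_i$ with integer charges $n_i$, put
\[
j_*=\sum_in_i\nabla^\perp G_\e(\cdot-x_i),\qquad\mathcal N(r)=\sum_{|x_i-x_j|\le r}n_in_j .
\]
For a constant $A>2$, call $r$ \emph{regular} if no distance $|x_i-x_j|$ lies in $[r/A,Ar]$. At a regular scale the points fall into clusters of diameter less than $r/A$, and $\mathcal N(r)=\sum D^2$, where $D$ runs over the total charges of the clusters. For boundedly many points, the other scales have bounded measure with respect to $dr/r$.

\begin{prop}\label{p:static}
Fix $M$ and $0<\sigma<\sigma'<1$. There are constants $C$ and $A$ such that the following holds for small $\e$. Suppose that $w\in H^2(\T^2)$ and
\begin{equation}\label{e:static}
\Delta w+\frac a{\e^2}(1-|w|^2)w=f,\qquad E_\e(w)\le M\lambda,\qquad\|f\|_{L^2}\le M\e^{-\sigma}.
\end{equation}
Then there are at most $C$ points $x_i$, and integers $|n_i|\le C$ of sum zero, such that
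\begin{gather}
\Big\|J(w)-\pi\sum n_i\delta_{x_i}\Big\|_{\Wdot}\le C\e\sqrt\lambda,\label{e:loc}\\
\int\omega^4\Big(\big|\nabla w-i\hat w(j_*+\mathcal Pj)\big|^2+\Pi\Big)\le C,\label{e:weighted}
\end{gather}
where $\omega=(1+\dist(\cdot,\{x_i\})/\e)^{(1-\sigma)/4}$, the distance being $1$ if there are no points. For regular $r\in[A\e,\e^{\sigma'}]$, every cluster has nonzero charge and $\mathcal N(r)$ does not depend on $r$.
\end{prop}

The proof is in the Appendix. We also use that, for a Lipschitz matrix field $B$,
\begin{equation}\label{e:jstar}
\int B:(j_*\otimes j_*)=\pi\sum_{i,j}n_in_j\tr B(x_i)\log\frac1{\e+|x_i-x_j|}+O(\|B\|_{W^{1,\infty}}).
\end{equation}
Indeed, for each pair the disc of radius $2(\e+|x_i-x_j|)$ about $x_i$ contributes a bounded amount. Outside it we may replace both kernels by $i(x-x_i)/|x-x_i|^2$ and $B$ by $B(x_i)$.

Since $j_*$ is orthogonal to $\mathcal Pj$ and $\int\omega^{-4}|j_*|^2\le C$, \eqref{e:weighted} gives
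\[
\int|\nabla w|^2\ge\int|j_*|^2+\|\mathcal Pj\|_{L^2}^2-C\|\mathcal Pj\|_{L^2}-C .
\]
With \eqref{e:jstar} and $a=1+O(1/\lambda)$ this yields
\begin{equation}\label{e:lower}
E_\e(w)\ge\pi\int_\e^1\mathcal N(r)\frac{dr}r-C .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:damped}]
By \eqref{e:energy}, $E_\e(w(t))\le C\lambda$ and
\begin{equation}\label{e:diss}
\int_0^T\|\p_tw\|_{L^2}^2\,dt\le C\lambda/\kappa .
\end{equation}
Write $\mathcal Pj=\m_\e+\nabla\vartheta$, where $\m_\e=\int j$ and $\int\vartheta=0$. Put $P=\|\nabla\vartheta\|_{L^2}^2$ and $\m=-2\pi i\sum d_k\xi_k$. In terms of $(\xi,\m)$, the law \eqref{e:ode} is
\begin{equation}\label{e:system}
\dot\xi_k=-2\m-2\sum_{l\ne k}d_l\nabla^\perp G(\xi_k-\xi_l)+d_k\nabla^\perp Q(\xi_k),\qquad\dot\m=2\pi\sum_k\nabla Q(\xi_k).
\end{equation}

\smallskip
1. We first show that the sound is damped:
\begin{equation}\label{e:sound}
\int_0^TP\,dt\to0 .
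\end{equation}
Multiply \eqref{e:mass} by $\vartheta$, and use $\|\vartheta\|_{L^4}\le C\sqrt P$ and $\|w\|_{L^4}\le C$. With \eqref{e:diss} we obtain
\[
\int_0^TP\,dt\le C\kappa\lambda+\frac C\lambda+C\Big|\int_0^T\!\!\int\vartheta\,\p_t(|w|^2-1)\Big| .
\]
Integrate the last term by parts in time. The boundary terms are $O(\e\lambda)$. By \eqref{e:jJ},
\[
\p_t\vartheta=(iw,\p_tw)-\int(iw,\p_tw)+2\Delta^{-1}\dv V,
\]
so $\|\p_t\vartheta\|_{L^p}\le C_p\sqrt\lambda\,\|\p_tw\|_{L^2}$ for $p<2$.

The function $1-|w|^2$ is $O(\e\sqrt\lambda)$ in $L^2$ and $O(\lambda)$ in every $L^b$ with $b<\infty$. So for any $\nu>0$ it is $O(\e^{1-\nu})$ in $L^{p'}$, if $p$ is close to $2$. By \eqref{e:diss} the remaining integral is $O(\lambda\e^{1-\nu-\beta/2})$. This proves \eqref{e:sound}, since $\beta<2$.

\smallskip
2. Choose $\beta/2<\sigma<\sigma'<1$ such that
\[
\limsup\lambda^{-1}E_\e(w(0))<\pi(n+2-2\sigma').
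\]
Call $t$ \emph{good} if $\|\p_tw\|_{L^2}\le\e^{-\sigma}$. At good times \eqref{e:static} holds. By \eqref{e:diss}, the other times have measure $O(\lambda\e^{2\sigma-\beta})$.

Fix $r_1$ such that the discs $B(\xi_k(t),4r_1)$ are embedded and disjoint, and put $r_*=r_1/10$. Let $T_\e\le T$ be the largest time up to which
\[
\Big\|J-\pi\sum d_k\delta_{\xi_k}\Big\|_{\Wdot}+|\m_\e-\m|\le r_* .
\]
By \eqref{e:jJ}, \eqref{e:mom} and \eqref{e:diss}, both $\m_\e$ and $\int\varphi J$, for smooth $\varphi$, change by $O(\lambda|t-t'|+\sqrt\kappa\lambda)$ between times $t$ and $t'$. By compactness of the Jacobians, $J$ then changes by $o(1)$ in $\Wdot$ when $|t-t'|\le\lambda^{-2}$. In particular $T_\e\ge\lambda^{-2}$, and each time in $[0,T_\e]$ is within $\lambda^{-2}$ of a good time in $[0,T_\e]$.

\smallskip
3. We claim that there are no hidden vortices at good times $t\le T_\e$. Test \eqref{e:loc} with the cone $d_k(r_1-|x-\xi_k|)_+$. At every regular scale below a small constant, this shows that $B(\xi_k,r_1)$ contains a cluster whose charge has the sign of $d_k$. Hence $\mathcal N(r)\ge n$ at these scales.

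Let $\mathcal N_0$ be the common value of $\mathcal N(r)$ for regular $r\in[A\e,\e^{\sigma'}]$. By \eqref{e:lower},
\[
E_\e(w)\ge\pi\big(\mathcal N_0(1-\sigma')+n\sigma'\big)\lambda-C,
\]
so $\mathcal N_0<n+2$. The total charge is zero, so both $\mathcal N_0$ and $n$ are even. Thus $\mathcal N_0=n$.

Since all clusters have nonzero charge, there are exactly $n$ of them at each of these scales, and their charges are the $d_k$. Let $\bar x_k$ be a point of the $k$-th cluster. All the $x_i$ lie within $\e^{\sigma'}$ of the $\bar x_k$, and the same test gives $|\bar x_k-\xi_k|\le r_*$. Now \eqref{e:jstar} and \eqref{e:weighted} give, for fixed Lipschitz $B$,
\begin{equation}\label{e:equi}
\frac1\lambda\int B:(\nabla w\otimes\nabla w)=\pi\sum_k\tr B(\bar x_k)+o(1)(1+P).
\end{equation}

\smallskip
4. Let $\chi$ be a cutoff that equals $1$ on $B(0,r_1)$ and is supported in $B(0,2r_1)$. For a unit vector $v$, take
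\[
\varphi=\chi(x-\xi_k(t))\,v\cdot(x-\xi_k(t)),
\]
and put $Y=\nabla^\perp\varphi$ in \eqref{e:mom}. The damping term is $O(\sqrt\kappa\lambda)$ in $L^1(0,T)$. The other terms are $O(\lambda)$ at all times, so the times that are not good contribute $o(1)$.

At good times the term containing $\Pi$ is $O(1/\lambda)$. By \eqref{e:equi}, the term containing $\nabla a\cdot\nabla w$ is $\pi\,iv\cdot\nabla Q(\bar x_k)+o(1)(1+P)$.

The field $\nabla Y$ is supported in an annulus that contains no vortices. On this annulus, by \eqref{e:weighted}, we may replace $\nabla w\otimes\nabla w$ by $\bar\jmath\otimes\bar\jmath$, where
\[
\bar\jmath=\m_\e+\sum_ld_l\nabla^\perp G(\cdot-\bar x_l),
\]
with an $L^1$ error $o(1)+O(\sqrt P+P)$. Away from the $\bar x_l$, the tensor $\bar\jmath\otimes\bar\jmath-\frac12|\bar\jmath|^2\mathrm{Id}$ is divergence free. Shrinking the inner circle of the annulus to $\bar x_k$, we get
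\[
-\int\nabla Y:(\bar\jmath\otimes\bar\jmath)=2\pi d_k\,v\cdot\Big(\m_\e+\sum_{l\ne k}d_l\nabla^\perp G(\bar x_k-\bar x_l)\Big).
\]

Denote the right side of the first equation in \eqref{e:system} by $\mathcal V_k(\xi,\m)$. Using \eqref{e:jJ}, \eqref{e:loc} and \eqref{e:sound}, we conclude that at good times
\[
\frac d{dt}\int\varphi J=\pi d_k\,v\cdot\big(\mathcal V_k(\bar x,\m_\e)-\mathcal V_k(\xi,\m)\big),\qquad\dot\m_\e=2\pi\sum_k\nabla Q(\bar x_k),
\]
up to errors that tend to zero in $L^1(0,T_\e)$. The second equation comes from taking $Y$ constant.

At good times we also have $\int\varphi J=\pi d_k\,v\cdot(\bar x_k-\xi_k)+o(1)$. Let $Z$ be the sum of $|\m_\e-\m|$ and of the quantities $|\int\varphi J|$, over $k$ and two coordinate directions $v$. Then $\dot Z\le CZ$ up to an error that tends to zero in $L^1(0,T_\e)$, and $Z(0)\to0$. So $Z\to0$ uniformly on $[0,T_\e]$.

By \eqref{e:loc}, the quantity that defines $T_\e$ tends to zero uniformly at good times. By Step 2 it does so at all times in $[0,T_\e]$. Hence $T_\e=T$ for small $\e$, and \eqref{e:conv} holds.
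\end{proof}

\appendix

\section{Estimates on Nearly Stationary Maps}

The argument below adapts the methods of \cite{BBH} and of Serfaty's study \cite{S} of the perturbed Ginzburg--Landau equation. We give it in full because we assume no pointwise bounds on $w$ or $\nabla w$.

\begin{proof}[Proof of Proposition \ref{p:static}]
We write $\eta=1-|w|^2$. For any vector field $Y$, pairing \eqref{e:static} with $Y\cdot\nabla w$ gives
\begin{equation}\label{e:poh}
\int(f,Y\cdot\nabla w)=\int\dv(aY)\,\Pi-\nabla Y:\Big(\nabla w\otimes\nabla w-\tfrac12|\nabla w|^2\mathrm{Id}\Big).
\end{equation}

\smallskip
1. We begin with local bounds. After a dilation by $1/\e$, the right side $\tilde f$ of \eqref{e:static} has $L^2$ norm $O(\e^{1-\sigma})$. By Kato's inequality, the dilated map satisfies
\[
\Delta|w|\ge a|w|(|w|^2-1)-|\tilde f| .
\]
Subtract the Dirichlet potential of $|\tilde f|$ on a disc of radius $4$, which is uniformly small. The Keller--Osserman bound \cite{B} then gives $|w|\le C$ on the disc of half the radius. So the dilated map is bounded in $H^2$ on unit discs.

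In the original variables, $w$ is bounded and H\"older continuous at scale $\e$, and $\|\nabla w\|_{L^4(B(x,\e))}\le C\e^{-1/2}$. In particular $\int_{B(x,\e)}\Pi\ge c$ at every point of $S=\{|w|\le\frac12\}$.

\smallskip
2. Next we count the cores. Let $\sigma<\sigma_1<\sigma_2<1$. In \eqref{e:poh} take $Y=\chi\cdot(x-x_0)$, where $\chi=1$ on $B(x_0,\e^{\sigma_2})$, $\chi=0$ outside $B(x_0,\e^{\sigma_1})$, and $|x-x_0||\nabla\chi|\le C/\lambda$. This gives
\begin{equation}\label{e:pot}
\int_{B(x_0,\e^{\sigma_2})}\Pi\le\frac C\lambda E_\e\big(w;B(x_0,\e^{\sigma_1})\big)+o(1).
\end{equation}
So each point of $S$ has energy at least $c\lambda$ within distance $\e^{\sigma_1}$, and $S$ is covered by boundedly many discs of radius $2\e^{\sigma_1}$.

By \eqref{e:pot} with smaller exponents, $\int\Pi\le C$ on the concentric discs of radius $3\e^{\sigma_1}$. A maximal $\e$-separated subset of $S$ therefore has bounded cardinality, and the open $\e$-discs about its points cover $S$. In each component of their union choose a point $x_i\in S$, and let $n_i$ be the degree of $w$ around that component.

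Let $\tilde\jmath$ be the current of $w/\max(|w|,\frac12)$. Then $|\tilde\jmath-j|\le|\eta||\tilde\jmath|$. The function $\curl\tilde\jmath$ is supported in these components and has integral $2\pi n_i$ over the $i$-th one. Its norm is $O(1)$ in $L^1$ and $O(1/\e)$ in $L^2$. Thus $|n_i|\le C$ and $\sum n_i=0$.

For every $\nu>0$ there is a $K$ such that, for small $\e$,
\begin{equation}\label{e:unif}
|\eta|\le\nu\qquad\text{outside }\bigcup_iB(x_i,K\e).
\end{equation}
Otherwise, Step 1 and \eqref{e:pot} would produce an entire solution of $\Delta v+(1-|v|^2)v=0$ with $|v|\ge\frac12$ and $0<\int(1-|v|^2)^2<\infty$. By Brezis--Merle--Rivi\`ere \cite{BMR}, this integral is $2\pi$ times the square of the degree at infinity. That degree is zero, a contradiction.

\smallskip
3. We turn to the weighted estimate. Put $h=\mathcal Pj$, and write
\[
\tilde\jmath=\nabla^\perp\psi+h+\mathcal P(\tilde\jmath-j),\qquad\Delta\psi=\curl\tilde\jmath .
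\]
By Step 2, $\nabla^\perp\psi-j_*$ is $O(\e^{-1/2})$ in $L^4$, and it is $O(\e/\dist(\cdot,\{x_i\})^2)$ outside the discs $B(x_i,C\e)$. Hence
\[
\|\omega\nabla\psi\|_{L^4}\le C\e^{-1/2},\qquad\|\omega^2(\nabla^\perp\psi-j_*)\|_{L^2}\le C .
\]
Since $\dv h=(iw,f)$, interpolation gives
\begin{equation}\label{e:h}
\|h\|_{L^4}\le C\lambda^{1/4}\e^{-\sigma/2},\qquad\text{and so}\qquad\|\omega h\|_{L^4}\le\e^{-1/2}.
\end{equation}

The weight $\omega^4$ belongs to the Muckenhoupt class $A_2$ with a uniform constant, because its reciprocal is comparable to a sum of boundedly many $A_1$ weights. So $\mathcal P$ is uniformly bounded on $L^2(\omega^4)$ and on $L^4(\omega^4)$ \cite{CF}. By \eqref{e:unif} and Step 1,
\[
\|\omega\tilde\jmath\|_{L^4}\le C\nu\|\omega\tilde\jmath\|_{L^4}+C_K\e^{-1/2}.
\]
For $\nu$ small we obtain $\|\omega\tilde\jmath\|_{L^4}\le C\e^{-1/2}$.

Now multiply the equation
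\[
-\Delta\eta+\frac{2a|w|^2}{\e^2}\eta=2|\nabla w|^2+2(w,f)
\]
by $\omega^4\eta$ and integrate. The discs $B(x_i,K\e)$ contribute $O(1)$. Outside them we have $|\eta|\le\nu$, $|\nabla\omega|\le\omega/(K\e)$ and $|\nabla w|^2\le C(|\nabla\eta|^2+|\tilde\jmath|^2)$. For $\nu$ small and $K$ large, Young's inequality gives
\[
\int\omega^4\Big(|\nabla\eta|^2+\frac{\eta^2}{\e^2}\Big)\le C+C\e^2\|\omega\tilde\jmath\|_{L^4}^4+C\e^2\|\omega^2f\|_{L^2}^2\le C .
\]
It follows that
\[
\|\omega^2\eta\tilde\jmath\|_{L^2}\le\|\omega\eta\|_{L^4}\|\omega\tilde\jmath\|_{L^4}\le C,
\]
and hence that $\|\omega^2\mathcal P(\tilde\jmath-j)\|_{L^2}\le C$.

Outside the cores,
\[
\nabla w-i\hat w(j_*+h)=\hat w\Big(\nabla|w|+i(|w|-1)\tilde\jmath+i(\nabla^\perp\psi-j_*)+i\mathcal P(\tilde\jmath-j)\Big),
\]
and each term has been estimated. Inside the cores, $\nabla w$, $j_*$ and $h$ are bounded in $L^2$. This proves \eqref{e:weighted}. Also $\|\tilde\jmath-j\|_{L^1}\le C\e\sqrt\lambda$, which gives \eqref{e:loc}.

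\smallskip
4. Finally, let $r\in[A\e,\e^{\sigma'}]$ be regular, and consider a cluster of charge $D$ that contains $x_i$. Put $y=x-x_i$. In \eqref{e:poh} take $Y=\chi(|y|/r)\,y$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The left side is $O(r\e^{-\sigma}\sqrt\lambda)=o(1)$.

The trace-free part of $\nabla Y$ is supported in the annulus $r\le|y|\le2r$. On this annulus $h=o(1)$ in $L^2$ by \eqref{e:h}, and $\omega^4\ge cA^{1-\sigma}$. Moreover
\[
j_*=\frac{D\,iy}{|y|^2}+O\Big(\frac1{Ar}+1\Big).
\]
The leading term of $j_*$ contributes $-\pi D^2$ to the right side of \eqref{e:poh}. By \eqref{e:weighted} we conclude that
\[
\pi D^2=2\int_{B(x_i,r)}\Pi+O\big(A^{-(1-\sigma)/2}\big)+o(1).
\]
The integral is at least $c$ by Step 1, so $D\ne0$ when $A$ is large. Summing over the clusters and using \eqref{e:weighted} once more,
\[
\pi\mathcal N(r)=2\int_{\T^2}\Pi+O\big(A^{-(1-\sigma)/2}\big)+o(1).
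\]
As $\mathcal N(r)$ is an integer, it does not depend on $r$ when $A$ is large.
\end{proof}

\end{document}
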